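\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\jet}{\mathcal{J}}
\newcommand{\Cs}{\mathcal{C}^s}
\newcommand{\Fs}{\mathcal{F}^s}
\newcommand{\Cw}{C^{m,\omega}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

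\title{The sharp finiteness number for smooth and for flat nonnegative extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many points must be tested in the Finiteness Principle for the cone $\Fs(\Rn)$ of flat nonnegative functions. If $m$ is the largest integer below $s$, the answer is
$N=\prod_{j=0}^m(m+2-j)^{\binom{n+j-2}{j}}$,
which equals $(m+2)!$ in the plane. The best general bound so far was $2^{\binom{m+n}{n}}$. We prove that $N$ is also the sharp finiteness number of $\Cw(\Rn)$, for all $m$, $n$ and $\omega$, and that $N^D$ is the sharp number for $C^{m,1}$ selection from convex subsets of $\R^D$.
\end{abstract}

\section{Introduction}

A \underline{modulus} is a continuous concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. For integers $m\ge0$ and $n\ge1$, the space $\Cw(\Rn)$ consists of the $C^m$ functions for which
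\[
\norm{F}_{\Cw(\Rn)}:=\max_{0\le k\le m}\sup_{x}|\nabla^kF(x)|+\sup_{x\ne y}\frac{|\nabla^mF(x)-\nabla^mF(y)|}{\omega(|x-y|)}
\]
is finite. Given $s>0$, let $m$ be the largest integer strictly below $s$ and let $\omega(r)=r^{s-m}$. The resulting space is denoted by $\Cs(\Rn)$, and also by $C^{m,1}(\Rn)$ if $s=m+1$. The cone $\Fs(\Rn)$ consists of the nonnegative $F\in\Cs(\Rn)$ with
\[
\norm{F}_{\Fs(\Rn)}:=\norm{F}_{\Cs(\Rn)}+\max_{1\le k\le m}\sup_x\left(\frac{|\nabla^kF(x)|^s}{F(x)^{s-k}}\right)^{1/k}<\infty .
\]
Here $0/0=0$, and the last term is absent if $m=0$. Ray and Schmidt-Hieber \cite{RSH17} introduced this cone in one variable in order to study the smoothness of roots. For a function $f$ on $E\subset\Rn$, the trace norms $\norm{f}_{\Cw(E)}$ and $\norm{f}_{\Fs(E)}$ are the infima of the norms of the extensions of $f$. They are infinite when there is no extension.

Jiang \cite[Theorem 1.3]{J23} proved a Finiteness Principle for this cone: for some $k^\sharp=k^\sharp(n,s)$, the norm $\norm{f}_{\Fs(E)}$ is comparable to the supremum of $\norm{f}_{\Fs(S)}$ over the sets $S\subset E$ with at most $k^\sharp$ points. He notes that, by \cite{BM07,JLO}, one can take $k^\sharp=2^{\dim\PP}$, where $\PP$ is the space of polynomials of degree at most $m$ on $\Rn$. The corresponding principle for $\Cw(\Rn)$ was conjectured by Brudnyi and Shvartsman \cite{BS94} and proved by Fefferman \cite{F05-Sh,F05-J}.

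\begin{problem}\label{prob}
What is the least admissible $k^\sharp$ for $\Fs(\Rn)$, and what is it for $\Cw(\Rn)$?
\end{problem}

We solve Problem \ref{prob} in every dimension and for every order of smoothness. In both cases the answer is
\begin{equation}\label{eq:N}
N(m,n):=\prod_{\beta\in\mathbb{N}_0^{n-1},\ |\beta|\le m}(m+2-|\beta|)=\prod_{j=0}^m(m+2-j)^{\binom{n+j-2}{j}} ,
\end{equation}
where $N(m,1)=m+2$.

\begin{theorem}[Sharp Finiteness Principle for $\Fs$]\label{thm:flat}
Let $n\ge1$ and $s>0$, let $m$ be the largest integer strictly below $s$, and let $N=N(m,n)$.
\begin{enumerate}[(A)]
\item For every $E\subset\Rn$ and every $f:E\to[0,\infty)$,
\[
\norm{f}_{\Fs(E)}\le C(n,s)\sup_{S\subset E,\ \#S\le N}\norm{f}_{\Fs(S)} .
\]
\item There are a closed set $E\subset\Rn$ and a function $f:E\to[2,4]$ with no extension in $\Cs(\Rn)$, for which $\sup_{S\subset E,\,\#S<N}\norm{f}_{\Fs(S)}<\infty$.
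\end{enumerate}
\end{theorem}

We deduce this from the solution of the unconstrained problem.

\begin{theorem}[Sharp Finiteness Principle for $\Cw$]\label{thm:smooth}
Let $m\ge0$ and $n\ge1$, let $\omega$ be any modulus, and let $N=N(m,n)$.
\begin{enumerate}[(A)]
\item For every $E\subset\Rn$ and every $f:E\to\R$,
\[
\norm{f}_{\Cw(E)}\le C(m,n)\sup_{S\subset E,\ \#S\le N}\norm{f}_{\Cw(S)} .
\]
\item There are a closed set $E\subset\Rn$ and a function $f:E\to\R$ with no extension in $\Cw(\Rn)$, for which $\sup_{S\subset E,\,\#S<N}\norm{f}_{\Cw(S)}<\infty$.
\end{enumerate}
\end{theorem}

Apart from the elementary case $m=0$, the sharp number for $\Cw(\Rn)$ was known in two cases. The value $N(m,1)=m+2$ goes back to Whitney \cite{W34}. The value $N(1,n)=3\cdot2^{n-1}$ is due to Shvartsman \cite{Shv87} and, for general $\omega$, to Brudnyi and Shvartsman \cite{BS01}. For $m,n\ge2$ the best bound we know of is $2^{\dim\PP}$, proved independently by Bierstone and Milman \cite{BM07} and by Shvartsman \cite{Shv08}; the optimal value is recorded as unknown in \cite{FIL16}. For example, $N(2,2)=24$ and $N(3,2)=120$, where that bound gives $64$ and $1024$. For fixed $n$ and large $m$, the order of $\log N(m,n)$ is $m^{n-1}\log m$, while that of $\dim\PP$ is $m^n$. As we recall it, the product \eqref{eq:N} was conjectured by Shvartsman to be the sharp value for $\Cw(\Rn)$. We have no precise reference for the conjecture, and we claim credit only for the proof.

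Our argument allows convex constraints and vector values. A \underline{selection} on $S$ of a family of sets $K(x)\subset\R^D$ is a map $F:\Rn\to\R^D$ with $F(x)\in K(x)$ for all $x\in S$.

\begin{theorem}[Sharp Finiteness Principle for selection]\label{thm:selection}
Let $m\ge0$ and $n,D\ge1$, and let $N=N(m,n)$. All norms are taken in $C^{m,1}(\Rn,\R^D)$.
\begin{enumerate}[(A)]
\item Let $E\subset\Rn$, and let $K(x)\subset\R^D$ be closed and convex for each $x\in E$. If every $S\subset E$ with $\#S\le N^D$ has a selection of norm at most $1$, then $E$ has a selection of norm at most $C(m,n,D)$.
\item If $N^D$ is replaced by a smaller number, then (A) fails for every constant, even for finite $E$ and affine hyperplanes $K(x)$.
\end{enumerate}
\end{theorem}

Fefferman, Israel and Luli \cite{FIL16} proved (A) with a large finiteness number, which Jiang, Luli and O'Neill \cite{JLO} lowered to $2^{D\dim\PP}$. For $m=0$ we recover the number $2^D$ known from Lipschitz selection \cite{FS18}. As in \cite{FIL16}, one may take $K(x)=\{f(x)\}$ on the given set and $K(x)=[0,\infty)$ elsewhere. Thus $N(m,n)$ points also suffice for interpolation by nonnegative $C^{m,1}$ functions, with no flatness condition, and Theorem \ref{thm:flat}(B) shows that fewer do not.

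For the upper bounds we follow the general plan of \cite{BM07,Shv08,JLO}. The known Finiteness Principles reduce the problem to sets of bounded size, which are then studied through duality and a tree of clusters. In that approach, linear dependence in $\PP$ bounds the depth of the tree, and this leads to $2^{\dim\PP}$. Our new step is to use multiplication by one coordinate $t$ as well. The monomials of $\PP$ split into chains $z^\beta,tz^\beta,\dots,t^{m-|\beta|}z^\beta$, and we show in Section \ref{sect:lattice} that a chain of length $d$ costs a factor $d+1$ rather than $2^d$. Section \ref{sect:fp} derives parts (A) from this by a compactness argument, so the multiplicative constants are not explicit. Section \ref{sect:sharp} constructs the extremal sets for parts (B), and can be read independently of Sections \ref{sect:lattice} and \ref{sect:fp}.

\section{Definitions and notations}

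We take $|\nabla^kF|$ to be the Euclidean norm of the tensor of $k$-th derivatives, so that our norms are invariant under rigid motions. The other usual choices change them by bounded factors. The same definitions apply to $\R^D$-valued functions. We abbreviate $\norm{F}=\norm{F}_{\Cw(\Rn)}$ and $\norm{f}_S=\norm{f}_{\Cw(S)}$, with $\norm{f}_\varnothing=0$. The Taylor polynomial of degree $m$ of $F$ at $x$ is $\jet_xF$. We write $\one_S$ for the indicator function of $S$, and $\one_x=\one_{\{x\}}$.

The coordinates on $\Rn$ are $(t,z)\in\R\times\R^{n-1}$. The standard bases of $\R^{n-1}$ and $\R^D$ are $(\be_b)$ and $(\bv_k)$. We put
\[
\BB=\{\beta\in\mathbb{N}_0^{n-1}:|\beta|\le m\},\qquad d_\beta=m+1-|\beta| ,
\]
with $\BB=\{0\}$ when $n=1$. Thus $\dim\PP=\sum_{\beta\in\BB}d_\beta$ and $N(m,n)=\prod_{\beta\in\BB}(d_\beta+1)$.

Unless more parameters are shown, $C$ and $c$ are positive constants depending only on $m,n,D$. A modulus is nondecreasing and $\omega(r)/r$ is nonincreasing. Therefore
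\begin{equation}\label{eq:omega}
\min(1,r/\delta)\le\omega(r)/\omega(\delta)\le\max(1,r/\delta)\qquad(r,\delta>0).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $F\in\Cw(\Rn,\R^D)$, $\chi\in C_c^\infty(\Rn)$ and $0<\delta\le1$.
\begin{enumerate}[(A)]
\item $\norm{\chi F}\le C\norm{\chi}_{C^{m+1}}\norm{F}$.
\item $\norm{\chi(\cdot/\delta)}\le C(\chi)\,\delta^{-m}/\omega(\delta)$.
\item If $\jet_xF=0$, then $\norm{\chi((\cdot-x)/\delta)F}\le C(\chi)\norm{F}$.
\item If $\supp F\subset B(0,2)$ and $\Phi$ is a polynomial map of $\Rn$ with polynomial inverse, then $\norm{F\circ\Phi}\le C(\Phi)\norm{F}$. The constant depends on $\Phi$ only through bounds for the degrees and coefficients of $\Phi$ and $\Phi^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (A), (B) and (D) follow from the product and chain rules and \eqref{eq:omega}. For (C), let $\norm{F}=1$ and let $G$ be the product. By Taylor's theorem, $|\nabla^kF|\le C(\chi)\delta^{m-k}\omega(\delta)$ for $k\le m$ within distance $\delta$ of the support of the cutoff. Hence $G$ obeys the same bounds everywhere. This controls the sup norms, and also $|\nabla^mG(u)-\nabla^mG(u')|$ when $r=|u-u'|\ge\delta$. When $r<\delta$, the product rule bounds this difference by $C(\chi)(\omega(r)+r\omega(\delta)/\delta)\le C(\chi)\omega(r)$.
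\end{proof}

\section{A counting theorem for lattices}\label{sect:lattice}

This section is purely algebraic. We work over a field with infinitesimals, which lets us treat all the scales of a degenerating finite set at once.

\subsection{Lattices and clusters}

Let $\K\supset\R$ be an ordered field. Let $\OO$ be the ring of elements bounded in absolute value by a real number, and let $\oo\subset\OO$ be the ideal of elements smaller in absolute value than every positive real. Then $\OO/\oo=\R$, and the elements of $\OO\setminus\oo$ are units of $\OO$.

A \underline{lattice} in a finite-dimensional $\K$-vector space is the $\OO$-span $X$ of a basis. We write $\overline X$ for the real vector space $X/\oo X$. We use three standard facts.
\begin{enumerate}[({L}1)]
\item If $Y$ is a $\K$-subspace, then $Y\cap X$ is a lattice in $Y$, and its image in $\overline X$ has dimension $\dim_\K Y$.
\item If $A\subset X$ is an $\OO$-submodule and $X=A+\oo X$, then $X=A$.
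\item If $g_1,\dots,g_r\in X$ are independent in $\overline X$, and $\sum\lambda_ig_i\in\oo X$ with $\lambda_i\in\K$, then every $\lambda_i$ lies in $\oo$. In particular, the $g_i$ are independent over $\K$.
\end{enumerate}
The first is Gaussian elimination, with an entry of largest absolute value as the pivot. The second is Nakayama's lemma. For the third, divide by the largest coefficient.

Let $E$ be a nonempty finite set and let $t:E\to\oo$ be injective. For nonempty $S\subset E$ put $\delta_S=\max_{x,y\in S}|t(x)-t(y)|$. If $\#S\ge2$, the relation $t(x)-t(y)\in\oo\delta_S$ is an equivalence relation on $S$ with at least two classes, which we call the \underline{children} of $S$. The \underline{clusters} are $E$, its children, their children, and so on, down to the singletons. We identify $\K^S$ with the space of functions $E\to\K$ that vanish off $S$. Functions are multiplied pointwise.

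\begin{theorem}\label{thm:count}
Let $M\subset\K^E$ be a lattice with $tM\subset M$. Let $p_1,\dots,p_B\in M$, and let $d_1,\dots,d_B$ be positive integers. For each $x\in E$ let $R_x\subset M$ be an $\OO$-submodule containing $\one_x$. Assume the following.
\begin{enumerate}[({H}1)]
\item $\one_x\notin\oo M$ and $\one_x-\one_y\in\oo M$ for all $x,y\in E$.
\item $\one_S\big((t-t(x))/\delta_S\big)^lR_x\subset M$ for all clusters $S$ with $\#S\ge2$, all $x\in S$ and all $l\ge0$.
\item $M=R_x+\sum_{b=1}^B\sum_{l=0}^{d_b-1}\OO\,t^lp_b$ for all $x\in E$.
\end{enumerate}
Then $\#E\le\prod_{b=1}^B(d_b+1)$.
\end{theorem}

In the application, $M$ comes from functions of bounded norm and $R_x$ from those whose jet at $x$ vanishes. For the rest of the section we assume these hypotheses, and that $\#E\ge2$.

\subsection{Localization to a cluster}

For a cluster $S$, a point $x\in S$ and a positive $\delta\in\K$ with $\delta\ge\delta_S$, define
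\[
X(S,\delta)=\Big\{g\in\K^S:\ \Big(\frac{t-t(x)}{\delta}\Big)^lg\in M\ \text{ for all }l\ge0\Big\}.
\]
This submodule of $M$ does not depend on $x$, increases with $\delta$, and is stable under multiplication by $(t-t(x))/\delta$. On $S$, that function is a root of a monic polynomial of degree $\#S$ over $\OO$, so only the exponents $l<\#S$ matter. Applying (L1) to the lattice $M^{\#S}$, we see that $X(S,\delta)$ is a lattice in $\K^S$. For the same reason, for $g\in\K^S$,
\begin{equation}\label{eq:small}
g\in\oo X(S,\delta)\iff\Big(\frac{t-t(x)}{\delta}\Big)^lg\in\oo M\ \text{ for all }l\ge0 .
\end{equation}
Put $\delta_E^+=1$, and put $\delta_S^+=\delta_{S'}$ if $S$ is a child of $S'$. Then $\delta_S/\delta_S^+\in\oo$ for every cluster $S$. We write $X_S=X(S,\delta_S^+)$. Note that $X_E=M$.

\begin{lemma}\label{lem:local}
Let $S$ be a cluster, let $x,y\in S$, and let $\tau=(t-t(x))/\delta_S^+$.
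\begin{enumerate}[(A)]
\item If $S$ has children $S_1,\dots,S_r$, then $X(S,\delta_S)=X_{S_1}\oplus\dots\oplus X_{S_r}$.
\item $\one_SR_x\subset X_S$ and $\tau\one_SR_x\subset\oo X_S$.
\item $\one_x-\one_y\in\oo X_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(A) Let $\sigma=(t-t(x))/\delta_S$. The monic polynomials with root sets $\sigma(S_i)$ and $\sigma(S\setminus S_i)$ have a resultant that is a unit of $\OO$. So they generate the unit ideal, and on $S$ the function $\one_{S_i}$ is a polynomial in $\sigma$ over $\OO$. Multiplication by $\one_{S_i}$ therefore preserves $X(S,\delta_S)$. Finally, $X(S,\delta_S)\cap\K^{S_i}=X_{S_i}$ by definition.

(B) If $\#S\ge2$, then (H2) says that $\one_SR_x\subset X(S,\delta_S)$. Both claims follow, since $\tau=(\delta_S/\delta_S^+)\sigma$. If $S=\{x\}$, apply (H2) and (A) to the parent of $S$, and note that $\tau(x)=0$.

(C) Use \eqref{eq:small}. For $l=0$ the condition is (H1), and for $l\ge1$ it holds because $\tau(S)\subset\oo$.
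\end{proof}

By (B), multiplication by $\tau$ acts on the real vector space
\[
H(S,x):=X_S/(\oo X_S+\one_SR_x).
\]
The action is nilpotent because $\tau(S)\subset\oo$. We record its Jordan type through the numbers
\[
h_j(S,x):=\dim H(S,x)/\tau^jH(S,x)\qquad(j\ge1).
\]

\subsection{From a cluster to its children}

The next lemma is the main step. It is important that the integers $k_i$ do not depend on $x$.

\begin{lemma}\label{lem:main}
Let $S$ be a cluster with children $S_1,\dots,S_r$. There are positive integers $k_1,\dots,k_r$, with sum $k$, such that for all $i$, all $x\in S_i$ and all $j\ge1$,
\begin{equation}\label{eq:main}
h_j(S_i,x)+\min(j,k-1)-\min(j,k_i-1)\le h_j(S,x).
\end{equation}
\end{lemma}

\begin{proof}
Write $X=X_S$ and $X'=X(S,\delta_S)\subset X$. Set
\[
V=\overline{X'},\qquad W=\ker\big(\overline{X'}\to\overline X\big).
\]
Let $\sigma=(t-t(x))/\delta_S$ for some $x\in S$. It acts on $V$, and changing $x$ only adds a real constant to this operator. By Lemma \ref{lem:local}(A), $V$ is the direct sum of the spaces $V_i=\overline{X_{S_i}}$. These are the generalized eigenspaces of $\sigma$, with distinct real eigenvalues $c_1,\dots,c_r$. We have
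\begin{equation}\label{eq:noinv}
W\text{ contains no nonzero $\sigma$-invariant subspace.}
\end{equation}
Indeed, if $g\in X'$ and $\sigma^lg\in\oo X\subset\oo M$ for all $l$, then $g\in\oo X'$ by \eqref{eq:small}.

\paragraph{Step 1: the integers $k_i$.}
By Lemma \ref{lem:local}(C) for $S_i$, all the functions $\one_x$ with $x\in S_i$ have the same class $e_i\in V_i$. It is nonzero by (H1), and $\sigma e_i=c_ie_i$. By Lemma \ref{lem:local}(C) for $S$, all differences $e_i-e_{i'}$ lie in $W$.

Call $v\in V$ \underline{admissible} if
\begin{itemize}
\item the cyclic subspace $\R[\sigma]v$ contains $e_1,\dots,e_r$, and
\item $v,\sigma v,\dots,\sigma^{k-2}v\in W$, where $k=\dim\R[\sigma]v$.
\end{itemize}
Admissible vectors exist. Take $v=\sum_i\lambda_ie_i$ with $\lambda_i=\prod_{i'\ne i}(c_i-c_{i'})^{-1}$. Then $k=r$, and $\sum_i\lambda_ic_i^l=0$ for $0\le l\le r-2$.

Fix an admissible $v$ with $k$ as large as possible. The minimal polynomial of $\sigma$ on $\R[\sigma]v$ has the form $\prod_i(\zeta-c_i)^{k_i}$, with $k_i\ge1$ and $\sum k_i=k$. This defines the $k_i$. Maximality gives
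\begin{equation}\label{eq:max}
v\notin(\sigma-c_i)W\qquad(1\le i\le r).
\end{equation}
For suppose that $v=(\sigma-c_i)v'$ with $v'\in W$. As $k_i\ge1$, the minimal polynomial of $v'$ is that of $v$ times $\zeta-c_i$. Moreover $v',\dots,\sigma^{k-1}v'$ lie in the span of $v',v,\dots,\sigma^{k-2}v$, hence in $W$. So $v'$ is admissible with $k+1$ in place of $k$, a contradiction.

\paragraph{Step 2: a flag in $V$.}
Now fix $i$ and $x\in S_i$, and define $\sigma$ and $\tau$ with this $x$. Then $c_i=0$, and $\tau=\rho\sigma$ with $\rho=\delta_S/\delta_S^+\in\oo$. Put $R=\one_SR_x$. By (H2), $R\subset X'$.

Choose $g_\nu\in X$ and integers $a_\nu\ge1$ such that the vectors $\tau^lg_\nu$, $0\le l<a_\nu$, project to a Jordan basis of $H(S,x)$. These vectors are in particular independent in $\overline X$. For $j\ge0$ let
\[
Y_j=\spn_\K\{\tau^lg_\nu:0\le l<a_\nu-j\},\qquad U_j=\text{the image of }Y_j\cap X'\text{ in }V .
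\]
Then $U_{j}\subset U_{j-1}$ and $\sigma U_j\subset U_{j-1}$ for $j\ge1$. By (L1),
\begin{equation}\label{eq:codim}
\dim U_0-\dim U_j=\sum_\nu\min(j,a_\nu)=h_j(S,x).
\end{equation}
By (L2), $X=(Y_0\cap X)+R$. As $R\subset X'$, this gives
\begin{equation}\label{eq:span}
X'=(Y_0\cap X')+R .
\end{equation}
We claim that
\begin{equation}\label{eq:sandwich}
U_1\subset W\subset U_0 .
\end{equation}
Let $P=\sum_\nu\sum_{l<a_\nu-1}\lambda_{\nu l}\tau^lg_\nu$ lie in $X'$. Then $\sum\lambda_{\nu l}\tau^{l+1}g_\nu=\rho\sigma P\in\oo X$. By (L3) all $\lambda_{\nu l}$ lie in $\oo$, so $P\in\oo X$. This proves the first inclusion. For the second, let $g\in X'\cap\oo X$. Then $g=P+\epsilon G$ with $P\in Y_0$, $\epsilon\in\oo$ and $G\in R\subset X'$. So $P$ lies in $X'$ and has the same class in $V$ as $g$.

\paragraph{Step 3: counting dimensions.}
Let $\pi$ be the composite projection $V\to V_i\to H(S_i,x)$. Since $\delta_{S_i}^+=\delta_S$, the operator that defines $h_j(S_i,x)$ is $\sigma$, and $\pi$ commutes with it. Also $\pi$ kills the image of $R$. By \eqref{eq:span}, $\pi$ therefore induces a surjection
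\[
\pi_j:U_0\to H(S_i,x)/\sigma^jH(S_i,x)
\]
for each $j\ge1$. We exhibit two independent subspaces of its kernel.

The first is $\sigma^jU_j$. If $u\in U_j$ and $\sigma^ju=0$, then $u,\dots,\sigma^{j-1}u$ span an invariant subspace of $U_1\subset W$, so $u=0$ by \eqref{eq:noinv}. Thus $\dim\sigma^jU_j=\dim U_j$.

The second is
\[
Z_j=\spn\{\sigma^lv:\ k_i-1\le l<\min(j,k-1)\}\subset W\subset U_0 ,
\]
which has dimension $\min(j,k-1)-\min(j,k_i-1)$. The $V_i$-component of $\sigma^{k_i-1}v$ lies in $\R[\sigma]v$ and is killed by $\sigma$. The kernel of $\sigma$ on this cyclic subspace is the line $\R e_i$, and $\pi e_i=0$ because $\one_x\in R_x$. Hence $\pi Z_j=0$.

Suppose that the two subspaces share a nonzero vector. After scaling, we get
\[
\sigma^lA(\sigma)v=\sigma^ju ,
\]
where $u\in U_j$, $l<j$, and $A$ is a real polynomial with $A(0)=1$ and $l+\deg A\le k-2$. Put $w=A(\sigma)v-\sigma^{j-l}u$, so that $\sigma^lw=0$. For $0\le l'<l$ we have $\sigma^{l'}A(\sigma)v\in W$ by admissibility, and $\sigma^{j-l+l'}u\in U_1\subset W$. So the invariant subspace generated by $w$ lies in $W$, and $w=0$ by \eqref{eq:noinv}. Writing $A(\zeta)=1+\zeta A_1(\zeta)$, we find
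\[
v=\sigma\big(\sigma^{j-l-1}u-A_1(\sigma)v\big)\in\sigma W .
\]
This contradicts \eqref{eq:max}.

It follows that $h_j(S_i,x)\le\dim U_0-\dim U_j-\dim Z_j$. By \eqref{eq:codim}, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $w_j=\log\frac{j+1}{j}-\log\frac{j+2}{j+1}>0$. For every integer $a\ge0$,
\begin{equation}\label{eq:weights}
\sum_{j\ge1}w_j\min(j,a)=\sum_{l=1}^a\sum_{j\ge l}w_j=\log(a+1).
\end{equation}
For each cluster define
\[
T(S)=\max_{x\in S}\exp\Big(\sum_{j\ge1}w_jh_j(S,x)\Big)\ge1 .
\]
Multiply \eqref{eq:main} by $w_j$ and sum over $j$. This gives $T(S_i)\le(k_i/k)T(S)$, and hence $\sum_iT(S_i)\le T(S)$. By induction, starting from the singletons, $\#S\le T(S)$ for every cluster.

On $H(E,x)$ the operator $\tau=t-t(x)$ agrees with $t$. By (H3), $H(E,x)/\tau^jH(E,x)$ is spanned by the classes of $t^lp_b$ with $l<\min(j,d_b)$. Thus $h_j(E,x)\le\sum_b\min(j,d_b)$, and \eqref{eq:weights} gives $T(E)\le\prod_b(d_b+1)$.
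\end{proof}

\section{Finiteness Principles}\label{sect:fp}

Throughout this section $N=N(m,n)$.

\subsection{Sets of bounded size}

In the terminology of \cite{Shv08}, the next result is a weak finiteness principle: its constant depends on the size of the set.

\begin{theorem}\label{thm:weak}
Let $\omega$ be a modulus, let $E\subset\Rn$ have $L<\infty$ points, and let $K(x)\subset\R^D$ be convex for each $x\in E$. Suppose that every $S\subset E$ with $\#S\le N^D$ has a selection of $\Cw$ norm at most $1$. Then $E$ has a selection of norm at most $C(m,n,D,L)$.
\end{theorem}

\begin{proof}
We induct on $L$, the case $L\le N^D$ being trivial. Let $L>N^D$. By the induction hypothesis and a rescaling of the sets $K(x)$, we may assume that each $E\setminus\{y\}$ has a selection $F_y$ with $\norm{F_y}\le1$. Suppose that $E$ has no selection of norm at most $A$. We show that $A$ cannot be arbitrarily large.

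\paragraph{Step 1: duality.}
Shrink each $K(x)$ to the convex hull of the points $F_y(x)$, $y\ne x$. For $\mu\in(\R^D)^E$ put $\norm{\mu}_*=\sup_{\norm{F}\le1}\sum_x\mu_x\cdot F(x)$. The convex sets $\prod_xK(x)$ and $\{F|_E:\norm{F}\le A\}$ are disjoint. Separating them, we obtain $\mu$ with
\[
\norm{\mu}_*=1,\qquad\sum_{x\in E}b_x\ge A,\qquad\text{where }b_x=\min_{v\in K(x)}\mu_x\cdot v .
\]
If $\varphi:E\to[0,\infty)$ vanishes at some point $y$, then
\[
\sum_x\varphi(x)b_x\le\sum_x\varphi(x)\,\mu_x\cdot F_y(x)\le\norm{\varphi\mu}_* .
\]
Given any $\varphi:E\to\R$, apply this to $\varphi-\min\varphi$ and to $\max\varphi-\varphi$, and add. The result is
\begin{equation}\label{eq:osc}
A(\max\varphi-\min\varphi)\le2\norm{\varphi\mu}_*+2\norm{\varphi}_\infty .
\end{equation}
For $g\in\R^E$ define
\[
|g|_\mu=\inf_{F\in\Cw(\Rn,\R^D)}\Big(\norm{F}+\sum_{x\in E}|g(x)-\mu_x\cdot F(x)|\Big).
\]
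This is the norm dual to $\varphi\mapsto\max(\norm{\varphi\mu}_*,\norm{\varphi}_\infty)$. The function $\varphi=1$ has dual norm $1$. Together with \eqref{eq:osc}, this yields
\begin{equation}\label{eq:critical}
|\one_x|_\mu=1,\qquad|\one_x-\one_y|_\mu\le4/A\qquad(x,y\in E).
\end{equation}
Lemma \ref{lem:basic}(A) gives
\begin{equation}\label{eq:mult}
|\chi g|_\mu\le C\norm{\chi}_{C^{m+1}}|g|_\mu\qquad(\chi\in C_c^\infty(\Rn)).
\end{equation}
For $x\ne y$, apply this to $g=\one_x-\one_y$ and a bump function with $\chi(x)=1$, $\chi(y)=0$. We get $\min(1,|x-y|)^{m+1}\le C/A$. So $\diam E$ is small when $A$ is large.

After a rigid motion we may assume that $0\in E$ and that
\begin{equation}\label{eq:graph}
|x-y|\le\Lambda|t(x)-t(y)|\qquad(x,y\in E),
\end{equation}
where $\Lambda=\Lambda(n,L)$. Indeed, for each pair, the directions of the $t$-axis that violate \eqref{eq:graph} form a subset of the sphere whose measure tends to zero as $\Lambda\to\infty$.

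\paragraph{Step 2: passage to a lattice.}
Suppose that we have such data $(\omega_\nu,E_\nu,\mu_\nu)$ with $A_\nu\to\infty$. We may assume $\diam E_\nu<1$. Label the points as $E_\nu=\{x_\nu:x\in E\}$, where $E$ is now a fixed index set with $L$ elements. Let $\mathcal U$ be a nonprincipal ultrafilter on $\mathbb N$, and let $\K$ be the ordered field of real sequences modulo equality on a set in $\mathcal U$. The first coordinates of the points $x_\nu$ define an injective map $t:E\to\oo$.

Let $M\subset\K^E$ consist of the classes of the sequences $g_\nu\in\R^E$ with $\sup_\nu|g_\nu|_{\mu_\nu}<\infty$. By Auerbach's lemma, for each $\nu$ there is a basis $(u_i)$ of $\R^E$ with $\max_i|\lambda_i|\le|\sum_i\lambda_iu_i|_{\mu_\nu}\le\sum_i|\lambda_i|$. Hence $M$ is a lattice, and $\oo M$ consists of the classes with $\lim_{\mathcal U}|g_\nu|_{\mu_\nu}=0$. By \eqref{eq:mult}, $tM\subset M$. By \eqref{eq:critical}, (H1) holds.

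The elements of $M$ are exactly the classes of the sequences
\begin{equation}\label{eq:rep}
g_\nu(y)=\mu_{\nu,y}\cdot F_\nu(y_\nu)+c_\nu(y)\qquad(y\in E),
\end{equation}
with $\norm{F_\nu}_{C^{m,\omega_\nu}}$ and $\norm{c_\nu}_\infty$ bounded. Let $R_x$ consist of those that have such a representation with $\jet_{x_\nu}F_\nu=0$. This is a submodule containing $\one_x$.

To check (H2), let $S\ni x$ be a cluster with $\#S\ge2$, and represent $\delta_S$ by a sequence $\delta_\nu\in(0,1]$. By \eqref{eq:graph}, the ratio $|y_\nu-x_\nu|/\delta_\nu$ is at most $\Lambda$ on a set in $\mathcal U$ if $y\in S$. If $y\notin S$, it tends to infinity along $\mathcal U$, because $x$ and $y$ lie in different children of a cluster that properly contains $S$. Take $\chi\in C_c^\infty(\Rn)$ equal to $t^l$ on $B(0,2\Lambda)$. Then the functions $\chi((\cdot-x_\nu)/\delta_\nu)$ represent $\one_S((t-t(x))/\delta_S)^l$. So (H2) follows from Lemma \ref{lem:basic}(C), whose constant does not depend on the modulus.

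To check (H3), let $p_{\beta,k}\in M$ be given by \eqref{eq:rep} with $c_\nu=0$ and $F_\nu=z^\beta\bv_k$ on $B(0,2)$. Here $\beta\in\BB$ and $1\le k\le D$. In a general representation \eqref{eq:rep}, subtract from $F_\nu$ its Taylor polynomial at $x_\nu$, multiplied by a fixed cutoff equal to $1$ on $B(0,2)$. That polynomial is a combination of the monomials $t^lz^\beta\bv_k$, $l<d_\beta$, with bounded coefficients. Thus (H3) holds, with the length $d_\beta$ attached to $p_{\beta,k}$.

Theorem \ref{thm:count} now gives $L\le\prod_{\beta\in\BB}(d_\beta+1)^D=N^D$, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{thm:smooth}(A) and \ref{thm:selection}(A)}

We quote two results.

\begin{theorem}[Fefferman \cite{F05-Sh,F05-J}; see also {\cite[Theorem 1.1]{Shv08}}]\label{thm:F}
There are $k_0$ and $C_0$, depending only on $m$ and $n$, such that
$\norm{f}_{\Cw(E)}\le C_0\sup_{S\subset E,\,\#S\le k_0}\norm{f}_{\Cw(S)}$
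for every modulus $\omega$, every $E\subset\Rn$ and every $f:E\to\R$.
\end{theorem}

\begin{theorem}[Fefferman, Israel and Luli {\cite[Theorem 3(B)]{FIL16}}]\label{thm:FIL}
There are $k_0$ and $C_0$, depending only on $m,n,D$, with the following property. Let $K(x)\subset\R^D$ be closed and convex for each $x\in\Rn$. If every set of at most $k_0$ points has a selection of $C^{m,1}$ norm at most $1$, then $\Rn$ has a selection of norm at most $C_0$.
\end{theorem}

In the setting of Theorem \ref{thm:selection}(A), put $K(x)=\R^D$ for $x\notin E$. By Theorem \ref{thm:weak}, every set of at most $k_0$ points has a selection of norm at most $C$. After rescaling, Theorem \ref{thm:FIL} gives the conclusion. Theorem \ref{thm:smooth}(A) follows in the same way from Theorem \ref{thm:F}, with $D=1$ and $K(x)=\{f(x)\}$. \qed

\subsection{Proof of Theorem \ref{thm:flat}(A)}

Here constants depend on $n$ and $s$. If $s\le1$, apply Theorem \ref{thm:smooth}(A) and take the positive part of the extension. Let $s>1$. We work at the lengthscale $f^{1/s}$, on which a flat function is essentially constant; see \cite{RSH17} and \cite[Lemma 3.1]{J23}.

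The norm of $\Fs$ is positively homogeneous. So we may assume that for each $S\subset E$ with $\#S\le N$ there is an extension $F_S\ge0$ of $f|_S$ with
\begin{equation}\label{eq:FS}
\norm{F_S}_{\Cs(\Rn)}\le1,\qquad|\nabla^kF_S|\le F_S^{1-k/s}\quad(0\le k\le m),
\end{equation}
and we must extend $f$ with $\Fs$ norm at most $C$. Differentiating $(F_S+\epsilon)^{1/s}$ and letting $\epsilon\to0$ shows that $F_S^{1/s}$ is $1$-Lipschitz. As $N\ge2$, the function $f^{1/s}$ is $1$-Lipschitz too. Extend it to a $1$-Lipschitz function $\rho:\Rn\to[0,1]$, and let $\Omega=\{\rho>0\}$.

Choose a maximal disjoint family of balls $B(x_i,\rho(x_i)/100)$ with $x_i\in\Omega$. Put $r_i=\rho(x_i)/10$ and $B_i=B(x_i,r_i)$. The balls $B(x_i,r_i/2)$ cover $\Omega$. If $B_i$ meets $B(x,\rho(x)/2)$, then $r_i$ is comparable to $\rho(x)$, and by comparing volumes there are at most $C$ such $i$. So there is a partition of unity $(\theta_i)$ on $\Omega$ with $\theta_i\ge0$, $\supp\theta_i\subset B_i$, and $|\nabla^k\theta_i|\le Cr_i^{-k}$ for $k\le m+1$.

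Fix $i$, and let $S\subset E\cap B_i$ be nonempty with $\#S\le N$. Since $9r_i\le\rho\le11r_i$ on $B_i$, we have $F_S^{1/s}\le15r_i$ on $B(x_i,3r_i)$. By \eqref{eq:FS}, the function $u\mapsto r_i^{-s}F_S(x_i+r_iu)$ has $\Cs$ norm at most $C$ on $B(0,3)$. Multiply it by a fixed cutoff equal to $1$ on $B(0,1)$, and apply Theorem \ref{thm:smooth}(A). We obtain $G_i$ with
\[
\norm{G_i}_{\Cs(\Rn)}\le C,\qquad G_i\Big(\frac{x-x_i}{r_i}\Big)=r_i^{-s}f(x)\ge9\quad(x\in E\cap B_i).
\]
If $E\cap B_i$ is empty, take $G_i=0$. Fix a smooth $\psi:\R\to[1,\infty)$ with $\psi(v)=v$ for $v\ge2$, and define
\[
F(x)=\sum_i\theta_i(x)\,r_i^s\,\psi\Big(G_i\Big(\frac{x-x_i}{r_i}\Big)\Big).
\]
Then $F=f$ on $E$; off $\Omega$, both vanish. The $i$-th summand has $k$-th derivatives at most $Cr_i^{s-k}$, and its $m$-th derivatives have $(s-m)$-H\"older seminorm at most $C$. Hence
\begin{equation}\label{eq:size}
F\ge c\rho^s,\qquad|\nabla^kF|\le C\rho^{s-k}\quad(0\le k\le m)
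\end{equation}
on $\Omega$. Since $\rho$ is Lipschitz and vanishes off $\Omega$, it follows that $F\in C^m(\Rn)$ and that \eqref{eq:size} holds everywhere.

If $|x-y|<\frac12\max(\rho(x),\rho(y))$, at most $C$ summands contribute to $\nabla^mF(x)-\nabla^mF(y)$, so this difference is at most $C|x-y|^{s-m}$. Otherwise \eqref{eq:size} gives the same bound. Finally, \eqref{eq:size} implies $|\nabla^kF|^s\le CF^{s-k}$. Thus $\norm{F}_{\Fs(\Rn)}\le C$. \qed

\section{Extremal sets}\label{sect:sharp}

Fix a modulus $\omega$. Parts (B) of our theorems rest on the following proposition. For $m=1$, examples of this kind are due to Shvartsman and Brudnyi \cite{Shv87,BS01}.

\begin{proposition}\label{prop:sharp}
For every $A>0$ there are a set $E\subset B(0,1)$ with $N(m,n)$ points and a function $f:E\to\R$ such that $\norm{f}_E>A$, while $\norm{f}_{E\setminus\{x\}}<1$ for all $x\in E$.
\end{proposition}

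We build $E$ in stages, one for each $\beta\in\BB$. At each stage we have a small set that determines $\partial_z^\beta F(0)$ and needs all its points to do so. We place $d_\beta+1$ copies of it along the $t$-axis and bend one of them slightly. The new set then determines the next derivative.

\subsection{Configurations}

Write $\alpha\prec\beta$ if $\alpha_i<\beta_i$ at the largest index $i$ where the two differ. Let $L_\beta=\prod_{\alpha\in\BB,\,\alpha\prec\beta}(d_\alpha+1)$.

\begin{definition}
Let $\beta\in\BB$ and $0<\varepsilon\le1$. A \underline{$(\beta,\varepsilon)$-configuration} is a set $E\subset B(0,\varepsilon)$ with $L_\beta$ points such that
\begin{enumerate}[({C}1)]
\item $\norm{z^\beta}_{E\setminus\{x\}}\le\varepsilon$ for every $x\in E$;
\item $\norm{z^\alpha}_E\le\varepsilon$ for every $\alpha\in\BB$ with $\alpha\succ\beta$;
\item $|\partial_z^\beta F(0)|\le\varepsilon\norm{F}$ for every $F\in\Cw(\Rn)$ that vanishes on $E$.
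\end{enumerate}
\end{definition}

The set $\{0\}$ is a $(0,\varepsilon)$-configuration for every $\varepsilon$.

\begin{lemma}\label{lem:socle}
Let $E\subset B(0,\varepsilon)$ be a nonempty set satisfying (C1). If $q$ is a polynomial with $q(0)=0$, then $\norm{qz^\beta}_E\le C(q)\varepsilon$.
\end{lemma}

\begin{proof}
Pick $x\in E$, and pick $F$ with $\norm{F}\le2\varepsilon$ and $F=z^\beta$ on $E\setminus\{x\}$. On all of $E$ we have $qz^\beta=(q-q(x))F+q(x)z^\beta$. Now use Lemma \ref{lem:basic}(A) and $|q(x)|\le C(q)\varepsilon$.
\end{proof}

The following setup serves for every stage. Let $E$ be a $(\beta,\varepsilon)$-configuration, let $d=d_\beta$, and let $h>0$ be small. Let $\Phi_j(t,z)=(t+jh,z)$ for $1\le j\le d$. Let $\Phi_0$ be a polynomial map with polynomial inverse that preserves $t$ and does not depend on $\varepsilon$. Put
\[
E'=\Phi_0(E)\cup\dots\cup\Phi_d(E).
\]
We always choose $h$ first and then take $\varepsilon$ much smaller. We write $o(1)$ for quantities that tend to zero with $\varepsilon$ when $h$ is fixed. The union is then disjoint, so $\#E'=(d+1)L_\beta$.

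Fix $\chi\in C_c^\infty(B(0,1/2))$ equal to $1$ near $0$. For a function $g$ on a set $S\subset E'$,
\begin{equation}\label{eq:patch}
\norm{g}_S\le C(h,\Phi_0)\max_j\norm{g\circ\Phi_j}_{E\cap\Phi_j^{-1}(S)} .
\end{equation}
Indeed, if $F_j$ extends $g\circ\Phi_j$, then $\sum_j(\chi(\cdot/h)F_j)\circ\Phi_j^{-1}$ extends $g$, and Lemma \ref{lem:basic} applies.

Next, suppose that $F$ vanishes on $\Phi_1(E),\dots,\Phi_d(E)$, and let $u(t)=\partial_z^\beta F(t,0)$. By (C3), $|u(jh)|\le\varepsilon\norm{F}$ for $1\le j\le d$. Since $u\in C^{d-1,\omega}(\R)$, its $d$-th difference with step $h$ is at most $Ch^{d-1}\omega(h)\norm{F}$. Therefore
\begin{equation}\label{eq:diff}
|\partial_z^\beta F(0)|\le C\big(h^{d-1}\omega(h)+\varepsilon\big)\norm{F}.
\end{equation}

Finally, for $0\le i\le d$ let $p_i$ be the polynomial of degree less than $d$ with $p_i(j)=\delta_{0j}$ (Kronecker's symbol) for all $j\in\{0,\dots,d\}\setminus\{i\}$. Put $q_{ij}(t)=\delta_{0j}-p_i(j+t/h)$. For every $x\in\Phi_i(E)$ and every $j$,
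\begin{equation}\label{eq:q}
\norm{q_{ij}(t)z^\beta}_{E\cap\Phi_j^{-1}(E'\setminus\{x\})}=o(1).
\end{equation}
For $j\ne i$ this is Lemma \ref{lem:socle}, as $q_{ij}(0)=0$. For $j=i$ one point of $E$ is omitted, and it follows from (C1).

\subsection{The inductive step}

\begin{lemma}\label{lem:config}
A $(\beta,\varepsilon)$-configuration exists for every $\beta\in\BB$ and every $\varepsilon\in(0,1]$.
\end{lemma}

\begin{proof}
Assume this for $\beta$ and all $\varepsilon$, and let $\beta'$ be the successor of $\beta$ in $\BB$. Then $\beta'=\beta-\gamma+\be_b$, where $\gamma$ and $b$ are as follows.
\begin{itemize}
\item Case I: $|\beta|<m$. Then $\gamma=0$ and $b=1$.
\item Case II: $|\beta|=m$. If $a$ is the least index with $\beta_a>0$, then $\gamma=\beta_a\be_a$ and $b=a+1$.
\end{itemize}
In both cases $\gamma_b=0$, the entries of $\beta'$ before the $b$-th vanish, and those after the $b$-th agree with those of $\beta$. Set
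\[
\kappa=\beta'_b,\qquad\eta=\omega(h)^{2/3},\qquad\theta=\eta h^{d-1},\qquad\Phi_0(t,z)=(t,\,z+\theta z^\gamma\be_b).
\]
The inverse of $\Phi_0$ is obtained by changing the sign of $\theta$. The set $E'$ has $L_{\beta'}$ points and lies in $B(0,C(h+\eta))$. We show that it satisfies (C1)--(C3) for $\beta'$, with errors that become arbitrarily small when first $h$ and then $\varepsilon$ are chosen small.

\paragraph{Condition (C1).}
Let $x\in\Phi_i(E)$, and put $P=z^{\beta'}-\kappa\theta\,p_i(t/h)z^\beta$. By the binomial theorem,
\[
P\circ\Phi_j=z^{\beta'}+\kappa\theta\,q_{ij}(t)z^\beta+\delta_{0j}Q\qquad(0\le j\le d),
\]
where
\[
Q=\sum_{l=1}^{\kappa-1}\theta^{l+1}\Big[\binom{\kappa}{l+1}-\kappa\binom{\kappa-1}{l}p_i(t/h)\Big]z^{\beta+l(\gamma-\be_b)} .
\]
The $l$-th term of $\chi(\cdot/h)Q$ is a fixed test function, dilated by $h$ and multiplied by
\[
\theta^{l+1}h^{|\beta|+l(|\gamma|-1)}=\eta h^m\big(\eta h^{m-|\beta'|}\big)^l\le\eta^2h^m .
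\]
So $G=(\chi(\cdot/h)Q)\circ\Phi_0^{-1}$ satisfies $\norm{G}\le C\eta^2/\omega(h)=C\omega(h)^{1/3}$, by Lemma \ref{lem:basic}(B) and (D). On $E$ we have $G\circ\Phi_j=\delta_{0j}Q$. Hence (C2) for $z^{\beta'}$, together with \eqref{eq:q} and \eqref{eq:patch}, gives $\norm{P-G}_{E'\setminus\{x\}}=o(1)$. The polynomial $z^{\beta'}-P$ has coefficients at most $C\theta h^{1-d}=C\eta$. Consequently
\begin{equation}\label{eq:C1}
\norm{z^{\beta'}}_{E'\setminus\{x\}}\le C\omega(h)^{1/3}+o(1).
\end{equation}

\paragraph{Condition (C2).}
Let $\alpha\in\BB$ with $\alpha\succ\beta'$. If $\alpha$ and $\beta'$ agree after the $b$-th entry, then $z^\alpha$ is $z^{\beta'}$ times a nonconstant monomial. In this case \eqref{eq:C1} and Lemma \ref{lem:socle}, applied to $E'$, show that $\norm{z^\alpha}_{E'}$ is small. Otherwise, let $\tilde\alpha$ be $\alpha$ with its first $b$ entries replaced by zeros. Then $\tilde\alpha\succ\beta$, and $z^{\tilde\alpha}\circ\Phi_j=z^{\tilde\alpha}$ for all $j$. By (C2) and \eqref{eq:patch}, $\norm{z^{\tilde\alpha}}_{E'}=o(1)$. The same then holds for its multiple $z^\alpha$.

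\paragraph{Condition (C3).}
Let $F$ vanish on $E'$, with $\norm{F}=1$. Apply (C3) to $F\circ\Phi_0$, after cutting $F$ off outside the unit ball. This gives $\partial_z^\beta(F\circ\Phi_0)(0)=o(1)$. We claim that
\begin{equation}\label{eq:chain}
\big|\partial_z^\beta(F\circ\Phi_0)(0)-\partial_z^\beta F(0)-\gamma!\,\theta\,\partial_z^{\beta'}F(0)\big|\le C\theta\,\omega(\theta).
\end{equation}
In Case I, $\Phi_0$ is a translation, and \eqref{eq:chain} follows from the mean value theorem. In Case II, $\Phi_0(0)=0$, so we may replace $F$ by $\jet_0F$. The monomial $z^\beta$ occurs in $z^\alpha\circ\Phi_0$ only if $\alpha=\beta-l(\gamma-\be_b)$ for some $l\ge0$. Since $\gamma_a=\beta_a>0$, only $\alpha=\beta$ and $\alpha=\beta'$ are possible, and the coefficients are $1$ and $\kappa\theta$. As $\kappa\beta!/\beta'!=\gamma!$, the left side of \eqref{eq:chain} is zero.

Dividing \eqref{eq:chain} by $\theta$ and using \eqref{eq:diff}, we obtain
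\[
|\partial_z^{\beta'}F(0)|\le C\omega(h)^{1/3}+C\omega(\theta)+o(1).
\]
This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\beta$ be the last element of $\BB$ and let $\Phi_0$ be the identity. Then $E'$ has $N(m,n)$ points. Let $f=z^\beta$ on $E$ and $f=0$ on the other copies. On $E$ we have $(f-p_i(t/h)z^\beta)\circ\Phi_j=q_{ij}(t)z^\beta$. So \eqref{eq:q} and \eqref{eq:patch} give
\[
\norm{f}_{E'\setminus\{x\}}\le Ch^{1-d}+o(1)\qquad(x\in E').
\]
If $F$ extends $f$, then (C3), applied to $F-\chi z^\beta$, gives $|\partial_z^\beta F(0)-\beta!|\le\varepsilon(\norm{F}+C)$. Comparing with \eqref{eq:diff}, we get $\norm{f}_{E'}\ge ch^{1-d}/\omega(h)$ for small $\varepsilon$. Since $\omega(h)\to0$ as $h\to0$, the set $E'$ and a suitable multiple of $f$ have the required properties.
\end{proof}

\subsection{Proof of Theorems \ref{thm:flat}(B) and \ref{thm:smooth}(B)}

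For $l=1,2,\dots$, take $(E_l,f_l)$ from Proposition \ref{prop:sharp} with $A=l$, and translate it by $(10l,0)$. Let $E$ be the union of the translates, a closed discrete set, and let $f=3+f_l$ on the $l$-th one. Then $f$ has no extension in $\Cw(\Rn)$.

A set $S\subset E$ with fewer than $N(m,n)$ points omits a point of each translate. Its part in the $l$-th translate therefore admits an interpolant of $f_l$ of norm at most $1$. Multiply these interpolants by disjointly supported translates of one cutoff with values in $[0,1]$, sum them, and add $3$. We obtain an extension of $f|_S$ with norm at most $C$ and values in $[2,4]$. This proves Theorem \ref{thm:smooth}(B). When $\omega(r)=r^{s-m}$, such a function has $\Fs$ norm at most $C(n,s)$, which proves Theorem \ref{thm:flat}(B). \qed

\subsection{Proof of Theorem \ref{thm:selection}(B)}

We run the construction once for each component of $F=(F_1,\dots,F_D)$. Each point $x$ of a configuration now carries a vector $\mu_x\in\R^D$. We say that $F$ agrees with $g$ at $x$ if $\mu_x\cdot F(x)=\mu_x\cdot g(x)$, and we understand trace norms and vanishing in this sense. The monomials are now the $z^\beta\bv_k$, ordered first by $k$ and then by $\beta$. For the monomial $z^\beta\bv_k$, condition (C2) concerns all later monomials, and (C3) concerns $\partial_z^\beta F_k(0)$. We start from $\{0\}$ with $\mu_0=\bv_1$.

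Lemma \ref{lem:socle} and \eqref{eq:patch}--\eqref{eq:q} hold as before, the vectors $\mu_x$ being carried along by the maps $\Phi_j$. So does the step from $z^\beta\bv_k$ to $z^{\beta'}\bv_k$. Its only new cases in (C2) are the multiples of $\bv_{k'}$ with $k'>k$, and $\bv_{k'}$ is treated like $z^{\tilde\alpha}$.

It remains to pass from $z^\beta\bv_k$, with $\beta$ last in $\BB$, to $\bv_{k+1}$. Let $\Phi_0$ be the identity, let $\theta=\omega(h)^{2/3}h^{d-1}$ as before, and define
\[
TF=F+\theta z^\beta F_{k+1}\bv_k .
\]
On the copy $\Phi_0(E)$, replace $\mu_x$ by the vector $\mu'_x$ for which $\mu_x'\cdot F(x)=\mu_x\cdot(TF)(x)$. The operator $T$ is inverted by changing the sign of $\theta$, so \eqref{eq:patch} holds with $Tg$ in place of $g\circ\Phi_0$.

For $P=\bv_{k+1}-\theta p_i(t/h)z^\beta\bv_k$, the functions $TP$ (for $j=0$) and $P\circ\Phi_j$ (for $j\ge1$) equal $\bv_{k+1}+\theta q_{ij}(t)z^\beta\bv_k$. This gives (C1) as above, with $Q=0$. For (C2), the nonconstant multiples of $\bv_{k+1}$ are covered by Lemma \ref{lem:socle}, and $T$ fixes $\bv_{k'}$ for $k'>k+1$. For (C3), the identity
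\[
\partial_z^\beta(TF)_k(0)=\partial_z^\beta F_k(0)+\beta!\,\theta F_{k+1}(0)
\]
takes the place of \eqref{eq:chain}.

After the last monomial, we finish as in the proof of Proposition \ref{prop:sharp}. Each monomial has multiplied the number of points by $d_\beta+1$, so the final set has $N(m,n)^D$ points. Every $\mu_x$ has first entry $1$, so the sets $K(x)=\{v:\mu_x\cdot v=\mu_x\cdot f(x)\}$ are hyperplanes. They have a selection of norm less than $1$ on each proper subset, while the least norm of a selection on the whole set is as large as we please. \qed

\end{document}
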